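# Half-delocalization of eigenstates on quantized symplectic tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the classical limits of eigenvectors of a quantized automorphism $A\in \mathrm{Sp}(2d,\mathbb Z)$ of the torus. For every $A$, every limit measure has at least half of the topological entropy. This proves the Anantharaman–Koch–Nonnenmacher entropy conjecture for all linear symplectic maps. If $d\ge2$ and all powers of $A$ are irreducible over $\mathbb Q$, which is the generic case, every limit measure dominates one half of Lebesgue measure. This fails for $d=1$: every hyperbolic $A\in\mathrm{SL}(2,\mathbb Z)$ has an ergodic limit measure that is singular with respect to Lebesgue measure.

## 1. Introduction

### 1.1 Setting

Let $\Lambda=\mathbb Z^{2d}$ and $\mathbb T=\mathbb R^{2d}/\Lambda$, with the standard symplectic form $\omega$. Write $e(t)=e^{2\pi i t}$, and $e_n(x)=e(\omega(n,x))$ for $n\in\Lambda$.

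A *quantization of $A\in\mathrm{Sp}(2d,\mathbb Z)$ at level $N$* consists of a Hilbert space of dimension $N^d$, an irreducible family of unitaries $W(n)$, $n\in\Lambda$, and a unitary $U$, such that

$$W(m)W(n)=e\Big(\frac{\omega(m,n)}{2N}\Big)W(m+n),\qquad UW(n)U^{-1}=W(An).\tag{1}$$

In particular $W(m)W(n)=e(\omega(m,n)/N)\,W(n)W(m)$, and each $W(Nn)$ is a scalar.

For even $N$, Manoliu [Ma, §§5, 9] constructs these objects by geometric quantization in a real polarization. There the Hilbert space has a basis indexed by the Bohr–Sommerfeld leaves, and $U$ comes from the Blattner–Kostant–Sternberg pairing. The operators $U$ are also called *quantum cat maps*. Definition (1) covers all levels and all Floquet parameters, as in [DJ].

A probability measure $\mu$ on $\mathbb T$ is a *semiclassical measure* of $A$ if there are quantizations at levels $N_j\to\infty$, and unit eigenvectors $\psi_j$ of $U$, with

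$$\langle W(n)\psi_j,\psi_j\rangle\to\mu(e_n)\qquad\text{for all } n\in\Lambda.$$

Equivalently, $\langle \mathrm{Op}(a)\psi_j,\psi_j\rangle\to\mu(a)$ for all smooth $a=\sum a_ne_n$, where $\mathrm{Op}(a)=\sum a_nW(n)$. Such a measure is $A$-invariant, and (1) gives

$$\langle W(m)\psi_j,W(n)\psi_j\rangle\to\mu(e_m\bar e_n)\qquad\text{for fixed } m,n.\tag{2}$$

The basic question is which invariant measures occur. We write $h(\mu)$ for the Kolmogorov–Sinai entropy. The topological entropy is $h_{\rm top}(A)=\sum_\alpha\log^+|\alpha|$, summed over the eigenvalues with multiplicity.

### 1.2 Previous results

*Equidistribution.* Under suitable hypotheses on $A$, the limit is Lebesgue measure for Hecke eigenvectors [KR1, Ke]. The same holds for arbitrary eigenvectors along a density-one set of levels [KR2, KORS]. It does not hold in general. For $d=1$, the measure $\frac12\delta_0+\frac12\mathrm{Leb}$ occurs [FND]. In higher dimension, Haar measures of invariant coisotropic subtori occur [Ke].

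*Entropy.* Anantharaman, Koch and Nonnenmacher conjectured that semiclassical measures of Anosov systems have entropy at least half the sum of the positive Lyapunov exponents; see [AKN] and [No, Conjecture 6 and §1.3]. For cat maps this says $h(\mu)\ge\frac12h_{\rm top}(A)$, which is known for $d=1$ [Br, No]. The best general bound is due to Rivière [Ri]:

$$h(\mu)\ge\sum_\alpha\max\big(\log|\alpha|-\tfrac12\log\lambda,\ 0\big),$$

where $\lambda$ is the spectral radius. It reaches the conjectured value only when all expanding eigenvalues have the same modulus.

*Support and Lebesgue component.* Call $A$ *totally irreducible* if the characteristic polynomial of $A^k$ is irreducible over $\mathbb Q$ for every $k\ge1$. For $d=1$ this means that $A$ is hyperbolic. Anderson and Lemke Oliver showed that 100% of the matrices in $\mathrm{Sp}(2d,\mathbb Z)$, ordered by norm, are totally irreducible [Ki, appendix]. For these matrices Kim [Ki] proved that semiclassical measures have full support, extending work of Schwartz [Sc] and Dyatlov–Jézéquel [DJ].

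For Anosov geodesic flows, Dyatlov [Dy, §4.1] conjectured that every semiclassical measure has a Liouville component of positive weight. On tori, Rivière and Wolf [RW] obtained a Lebesgue component of weight at least $\frac12$ for *joint* eigenvectors of suitable $\mathbb Z^r$-actions with $r\ge2$. For $d=1$, Faure and Nonnenmacher [FN] showed that the Lebesgue component weighs at least as much as the atomic part.

### 1.3 New results

**Theorem A.** *For every $A\in\mathrm{Sp}(2d,\mathbb Z)$, every semiclassical measure $\mu$ satisfies*

$$h(\mu)\ge\tfrac12h_{\rm top}(A).$$

No hyperbolicity, irreducibility or diagonalizability is assumed. The constant $\frac12$ is optimal in every dimension, by the examples in [FND, Ke].

**Theorem B.** *If $d\ge2$ and $A$ is totally irreducible, every semiclassical measure $\mu$ satisfies*

$$\mu\ge\tfrac12\,\mathrm{Leb}.$$

By compactness, it follows that $\langle\mathrm{Op}(a)\psi,\psi\rangle\ge\frac12\int a-o(1)$ as $N\to\infty$, for each smooth $a\ge0$ and uniformly over all unit eigenvectors. In a rational real polarization, the Bohr–Sommerfeld leaves over an open subset $\Omega$ of the leaf space therefore carry mass at least $\frac12\mathrm{vol}(\Omega)-o(1)$.

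**Theorem C.** *Let $A\in\mathrm{SL}(2,\mathbb Z)$ be hyperbolic and let $0\ne n\in\mathbb Z^2$. There is an $M\ge1$ such that, for the Riesz product*

$$\nu=\prod_{l\in\mathbb Z}\Big(1+\tfrac12\cos 2\pi\omega(A^{Ml}n,x)\Big)\,dx,$$

*the average $\mu=\frac1M\sum_{i=0}^{M-1}A^i_*\nu$ is a semiclassical measure of $A$. It is ergodic, and singular with respect to Lebesgue measure.*

So, for totally irreducible $A$, the analogue of Dyatlov's conjecture holds if and only if $d\ge2$. We do not know whether the constant in Theorem B can be improved. In particular, quantum unique ergodicity for these maps remains open.

### 1.4 Method

The earlier entropy and support theorems use propagation up to about the Ehrenfest time $\log N/\log\lambda$. We use the exact relations (1) beyond that time.

For Theorem A we apply a random Weyl operator to an eigenvector and study the von Neumann entropy of the resulting state. This entropy is subadditive in time. At short times it is bounded above in terms of $h(\mu)$. At long times a norm estimate in a number field forces it to be large.

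For Theorem B, a singular part of mass greater than $\frac12$ keeps certain correlations large at *all* times. Paley's inequality then forces a fixed multiple of $A^t/N$ to be nearly integral well past the Ehrenfest time. When $d\ge2$ this is impossible for Diophantine reasons.

For Theorem C we show that, at special levels, the quantization of a Riesz product is a positive operator.

The three proofs are independent of one another.

## 2. Proof of Theorem A

Write $S(\rho)=-\mathrm{Tr}\,\rho\log\rho$ and $D(\rho\|\rho')=\mathrm{Tr}\,\rho(\log\rho-\log\rho')$. We use three standard facts [Wa, Ch. 5].

- Relative entropy $D$ does not increase under quantum channels.
- A mixture of pure states has entropy at most the Shannon entropy of its weights.
- In dimension $q$, one has $|S(\rho)-S(\rho')|\le\frac12\|\rho-\rho'\|_1\log q+\log2$ (Fannes–Audenaert).

Fix eigenvectors $\psi_j$ with limit $\mu$. Constants $C$ in this section do not depend on $N$ or on the time $T$.

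### 2.1 The entropy of a random translation

For a $\Lambda$-valued random variable $X$ with finite range and a density matrix $\rho$, put

$$\Phi_X\rho=\mathbb E\,W(X)\rho W(X)^*,\qquad \Delta_\rho(X)=S(\Phi_X\rho)-S(\rho).$$

This is Holevo's quantity. Our use of it is in the spirit of the Alicki–Fannes dynamical entropy [AF]. Part (ii) below is a quantum form of the Kaimanovich–Vershik inequality.

**Lemma 1.** *Let $X$ and $Y$ be independent.*

*(i)* $\Delta_\rho(X+Y)=\Delta_\rho(Y)+\Delta_{\Phi_Y\rho}(X)$.

*(ii)* $0\le\Delta_{\Phi_Y\rho}(X)\le\Delta_\rho(X)$.

*(iii) If $\rho$ commutes with $U$, then $\Delta_\rho(AX)=\Delta_\rho(X)$.*

*Proof.* The phases in (1) cancel under conjugation, so $\Phi_X\Phi_Y=\Phi_{X+Y}=\Phi_Y\Phi_X$. This gives (i). Next,

$$\Delta_\rho(X)=\mathbb E\,D\big(W(X)\rho W(X)^*\,\big\|\,\Phi_X\rho\big).$$

Applying the channel $\Phi_Y$ to both arguments of $D$ gives (ii). In (iii) we have $\Phi_{AX}\rho=U(\Phi_X\rho)U^{-1}$. ∎

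Let $\mathcal B_T(R)=\{y+A^Tz:\ y,z\in\mathbb R^{2d},\ |y|,|z|\le R\}$. Here and below $A^T$ denotes the $T$-th power of $A$.

**Lemma 2.** *Fix $R$. For each $T$, let $X_T$ be a random variable in $\Lambda\cap\mathcal B_T(R)$ whose law does not depend on $j$. Then*

$$\limsup_{T\to\infty}\frac1T\lim_{j\to\infty}\Delta_{|\psi_j\rangle\langle\psi_j|}(X_T)\le h(\mu).$$

*Proof.* Let $(p_n)$ be the law of $X_T$. Its support has at most $e^{CT}$ points. The operator $\Phi_{X_T}|\psi_j\rangle\langle\psi_j|$ has the same nonzero eigenvalues as the Gram matrix of the vectors $\sqrt{p_n}\,W(n)\psi_j$. By (2), this Gram matrix converges to

$$G=\int u_xu_x^*\,d\mu(x),\qquad u_x=\big(\sqrt{p_n}\,e_n(x)\big)_n .$$

Hence the inner limit equals $S(G)$.

Take $0<\varepsilon<(1+\|A^{-1}\|)^{-1}$, and a finite partition $\mathcal P$ of $\mathbb T$ into Borel sets of diameter less than $\varepsilon$. Suppose $x,x'$ lie in the same atom of $\mathcal P_T=\bigvee_{t=0}^TA^t\mathcal P$. Then $A^{-t}(x-x')$ has a lift $w_t\in\mathbb R^{2d}$ with $|w_t|<\varepsilon$, for $0\le t\le T$. The vector $A^{-1}w_t-w_{t+1}$ is integral and has length less than $1$, so it vanishes. Thus, for $n=y+A^Tz\in\mathcal B_T(R)$,

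$$|\omega(n,w_0)|=|\omega(y,w_0)+\omega(z,w_T)|\le2R\varepsilon .$$

It follows that $\|u_x-u_{x'}\|\le4\pi R\varepsilon$.

Choose a point $x_P$ in each atom $P$ of $\mathcal P_T$, and put $G'=\sum_P\mu(P)\,u_{x_P}u_{x_P}^*$. Then $\frac12\|G-G'\|_1\le4\pi R\varepsilon$ and $S(G')\le H_\mu(\mathcal P_T)$. Therefore

$$S(G)\le H_\mu(\mathcal P_T)+4\pi R\varepsilon\, CT+\log 2 .$$

Divide by $T$, let $T\to\infty$, and then let $\varepsilon\to0$. ∎

### 2.2 Two algebraic lemmas

The first lemma uses a norm argument of the kind introduced by Garsia for Bernoulli convolutions.

**Lemma 3.** *Let $A$ be an automorphism of a lattice $\Gamma$ of rank $k$, with irreducible characteristic polynomial. Suppose that $s=\frac1k\sum_\alpha\log^+|\alpha|$ is positive. For all large $T$ there is a finite set $\mathcal D_T\subset\Gamma$ with the following properties.*

*(a) Each element has the form $y+A^Tz$, with $y,z$ in a bounded subset of $\Gamma\otimes\mathbb R$ independent of $T$.*

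*(b)* $\log|\mathcal D_T|\ge ksT-C$.

*(c) If $2Je^{sJT}<N$, then the map $(x_l)\mapsto\sum_{l=0}^{J-1}A^{lT}x_l$ is injective from $\mathcal D_T^{\,J}$ to $\Gamma/N\Gamma$.*

*Proof.* Identify $\Gamma$ with a finite-index subgroup of the ring of integers of $\mathbb Q(\alpha)$, so that $A$ is multiplication by an eigenvalue $\alpha$. For each embedding $\sigma:\mathbb Q(\alpha)\to\mathbb C$ put $r_\sigma=\max(1,|\sigma\alpha|)$. Then $\prod_\sigma r_\sigma=e^{ks}$. Define

$$\mathcal D_T=\{x\in5\Gamma:\ |\sigma x|\le r_\sigma^T\text{ for all }\sigma\}.$$

For (a), split $x$ into its components with $r_\sigma=1$ and with $r_\sigma>1$. The defining inequalities describe a symmetric convex body whose volume is a constant times $e^{ksT}$. So (b) follows from van der Corput's counting form of Minkowski's theorem.

For (c), suppose that $v=\sum_{l<J}\alpha^{lT}\delta_l$ lies in $N\Gamma$, where $\delta_l\in\mathcal D_T-\mathcal D_T$. Since $|\sigma v|\le2Jr_\sigma^{JT}$, the norm of $v$ has absolute value less than $N^k$. As $v/N$ is an algebraic integer, $v=0$.

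Suppose some $\delta_l$ is nonzero, and take the largest such $l$. Since $\delta_l/5$ is a nonzero algebraic integer, $|\sigma\delta_l|\ge5$ for some $\sigma$. This forces $r_\sigma>1$. But then $v=0$ gives

$$|\sigma\delta_l|\le\sum_{i\ge1}2r_\sigma^{T-iT}\le4$$

for large $T$, a contradiction. ∎

**Lemma 4.** *Let $V\subset\mathbb Q^{2d}$ be a symplectic subspace. If a density matrix $\rho$ commutes with $W(n)$ for all $n\in\Lambda\cap V$, then $S(\rho)\ge\frac12\dim V\cdot\log N-C_V$.*

*Proof.* Let $\dim V=2g$. Scaling a rational symplectic basis gives vectors $a_l,b_l\in\Lambda\cap V$ and an integer $q\ge1$ with $\omega(a_l,a_{l'})=0$ and $\omega(a_l,b_{l'})=q\delta_{ll'}$.

Each eigenspace of $\rho$ contains a joint eigenvector $u$ of the $W(a_l)$. It also contains the vectors $W(\sum_l i_lb_l)u$ with $0\le i_l<N/q$. These are joint eigenvectors with distinct joint eigenvalues. So every eigenvalue of $\rho$ has multiplicity at least $(N/q)^g$, and is therefore at most $(q/N)^g$. ∎

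### 2.3 Completion of the proof

Define the *slope* of an irreducible factor of the characteristic polynomial to be the average of $\log^+|\alpha|$ over its roots. The product of these roots is $\pm1$, so a factor and its reciprocal polynomial have the same slope. The generalized eigenspaces of $\alpha$ and $\alpha'$ are $\omega$-orthogonal unless $\alpha\alpha'=1$. Hence, for every $s$, the sum of the primary components of slope at least $s$ is symplectic.

Refine this filtration to a chain of rational invariant subspaces

$$0=V_0\subset V_1\subset\dots\subset V_r=\mathbb Q^{2d}$$

with irreducible quotients, of dimensions $k_i$ and slopes $s_1\ge\dots\ge s_r\ge s_{r+1}:=0$. Then $\sum k_is_i=h_{\rm top}(A)$, and $V_i$ is symplectic whenever $s_i>s_{i+1}$. Put $\Lambda_i=\Lambda\cap V_i$ and $\Gamma_i=\Lambda_i/\Lambda_{i-1}$.

Write $N=N_j$ and $\rho_0=|\psi_j\rangle\langle\psi_j|$. Let $\rho_i$ be the average of $W(n)\rho_0W(n)^*$ over $n\in\Lambda_i/N\Lambda_i$. It commutes with $U$, and with $W(n)$ for $n\in\Lambda_i$. The entropies $S_i=S(\rho_i)$ satisfy $0=S_0\le\dots\le S_r\le d\log N$. Summation by parts and Lemma 4 give

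$$\begin{aligned}\sum_is_i(S_i-S_{i-1})&=\sum_i(s_i-s_{i+1})S_i\\&\ge\frac{\log N}2\sum_i(s_i-s_{i+1})\dim V_i-C\\&=\frac{h_{\rm top}(A)}2\log N-C.\end{aligned}\tag{3}$$

Fix a large $T$. If $s_i=0$, put $X_i=0$. Otherwise take $\mathcal D_T\subset\Gamma_i$ from Lemma 3, lift each of its elements to $\Lambda_i$, and let $X_i$ be uniformly distributed on the lifts.

The lifts can be chosen in $\mathcal B_T(R)$ with $R$ independent of $T$. Indeed, given $x=y+A^Tz$, choose bounded real lifts $\tilde y,\tilde z$. A lattice lift of $x$ differs from $\tilde y+A^T\tilde z$ by a vector of $V_{i-1}\otimes\mathbb R$. This vector can be made bounded by changing the lift by an element of $\Lambda_{i-1}$.

We claim that, as $j\to\infty$ with $T$ fixed,

$$\Delta_{\rho_{i-1}}(X_i)\ge\frac{Ts_i(S_i-S_{i-1})}{\log N}-C-o(1).\tag{4}$$

We may assume $s_i>0$. Let $J$ be the largest integer with $2Je^{s_iJT}<N$, so that $J\sim\log N/(s_iT)$. Let

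$$Z=\sum_{l=0}^{J-1}A^{lT}X_i^{(l)},$$

where the $X_i^{(l)}$ are independent copies of $X_i$. By Lemma 1,

$$S(\Phi_Z\rho_{i-1})-S_{i-1}\le J\,\Delta_{\rho_{i-1}}(X_i).\tag{5}$$

For $n\in\Lambda_i$, the state $W(n)\rho_{i-1}W(n)^*$ depends only on the class of $n$ in $\Gamma_i/N\Gamma_i$. Averaging these states defines a channel from probability vectors on $\Gamma_i/N\Gamma_i$ to density matrices. It sends the uniform law to $\rho_i$, and the law of $Z$ to $\Phi_Z\rho_{i-1}$. By Lemma 3(c), the class of $Z$ is uniform on $|\mathcal D_T|^J$ elements. Monotonicity of relative entropy now gives

$$S_i-S(\Phi_Z\rho_{i-1})=D(\Phi_Z\rho_{i-1}\,\|\,\rho_i)\le k_i\log N-J\log|\mathcal D_T|.\tag{6}$$

For the equality in (6), note that $\rho_i$ is invariant under conjugation by $W(\Lambda_i)$ and is the average of the conjugates of $\Phi_Z\rho_{i-1}$. Hence $\mathrm{Tr}(\Phi_Z\rho_{i-1}\log\rho_i)=\mathrm{Tr}(\rho_i\log\rho_i)$.

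Add (5) and (6) and divide by $J$. Since $k_i\log N/J=k_is_iT+o(1)$, Lemma 3(b) gives (4).

Finally, take $X_1,\dots,X_r$ independent. The state $\rho_{i-1}$ is obtained from $\Phi_{X_1+\dots+X_{i-1}}\rho_0$ by a further uniform translation in $\Lambda_{i-1}/N\Lambda_{i-1}$. So Lemma 1(i) and (ii), followed by (4) and (3), give

$$\Delta_{\rho_0}(X_1+\dots+X_r)\ge\sum_i\Delta_{\rho_{i-1}}(X_i)\ge\frac T2h_{\rm top}(A)-C-o(1).$$

The sum $X_1+\dots+X_r$ lies in $\mathcal B_T(rR)$, and its law does not depend on $j$. Lemma 2 yields $h(\mu)\ge\frac12h_{\rm top}(A)$. ∎

## 3. Proof of Theorem B

Let $A$ be totally irreducible. Its eigenvalues are distinct. None of them is a root of unity, and neither is any ratio of two distinct eigenvalues. Consequently Lebesgue measure is ergodic, and the spectral radius $\lambda$ exceeds $1$ by Kronecker's theorem. The entries of $A^t$ are $O(\lambda^{|t|})$.

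The algebra $\mathbb K=\mathbb Q[A]$ is a number field of degree $2d$, and $\mathcal O=\mathbb Z[A]$ is a lattice in $\mathbb R[A]$. Extend the embeddings $\sigma:\mathbb K\to\mathbb C$ linearly to $\mathbb R[A]$, and define

$$\|X\|=\max_\sigma|\sigma X|,\qquad \delta(X)=\min_{Y\in\mathcal O}\|X-Y\|.$$

The function $\delta$ is bounded and continuous, and $\|Y\|\ge1$ for $0\ne Y\in\mathcal O$. For an integer $q\ge1$ put

$$L=\Big\lfloor\frac{\log N}{\log\lambda}\Big\rfloor,\qquad \Sigma_q(N)=\sum_{\substack{k\ge0\\2^{k+2}\le L}}\ \max_{2^k\le s<2^{k+1}}\delta\Big(\frac{qA^{L+s}}N\Big)^2 .$$

Theorem B follows at once from the next two propositions.

**Proposition 5.** *Suppose a semiclassical measure $\mu$, obtained along levels $N_j$, does not satisfy $\mu\ge\frac12\mathrm{Leb}$. Then $\Sigma_q(N_j)$ is bounded for some $q\ge1$.*

**Proposition 6.** *If $d\ge2$, then $\Sigma_q(N)\to\infty$ as $N\to\infty$, for every $q\ge1$.*

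### 3.1 Proof of Proposition 5

We use Paley's inequality [Pa] in the following form. For every polynomial $g(\theta)=\sum_{s\ge0}g_se(s\theta)$,

$$\sum_{k\ge0}\max_{2^k\le s<2^{k+1}}|g_s|^2\le C\|g\|_{L^1(\mathbb R/\mathbb Z)}^2,\tag{7}$$

with $C$ absolute. This follows from the usual statement for lacunary sequences by treating even and odd $k$ separately.

Write $N=N_j$ and $\psi=\psi_j$. Multiply $U$ by a scalar so that $U\psi=\psi$. Constants below do not depend on $j$ or $t$.

**Step 1: some correlation is large at every time.** The absolutely continuous part of $\mu$ is invariant. By ergodicity it equals $(1-p)\mathrm{Leb}$, and by assumption $p>\frac12$. Choose a Lebesgue-null Borel set of $\mu$-measure $p$. Its indicator function $f$ satisfies $\mathrm{Leb}(f)=0$ and

$$2\mu(f)^2-\mu(f^2)=2p^2-p>0.$$

Approximate $f$ in $L^2(\mu+\mathrm{Leb})$ by a real trigonometric polynomial, and subtract its small constant term. We obtain a real function $a=\sum_{n\in\mathcal F}a_ne_n$, with $\mathcal F\subset\Lambda\setminus\{0\}$ finite, such that $2\mu(a)^2>\mu(a^2)$.

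Let $\varphi=\mathrm{Op}(a)\psi$, and write $\varphi=c\psi+\varphi'$ with $\varphi'\perp\psi$. For all $t\in\mathbb Z$,

$$\mathrm{Re}\langle U^t\varphi,\varphi\rangle\ge|c|^2-\|\varphi'\|^2=2|c|^2-\|\varphi\|^2 .$$

By (2), the right side tends to $2\mu(a)^2-\mu(a^2)>0$. Put

$$F_{m,n}(t)=\langle U^tW(m)\psi,W(n)\psi\rangle=\langle W(-n)W(A^tm)\psi,\psi\rangle .$$

Expanding $\varphi$, we find $\varepsilon>0$ such that, for all large $j$,

$$\max_{m,n\in\mathcal F}|F_{m,n}(t)|\ge\varepsilon\qquad\text{for every }t\in\mathbb Z.\tag{8}$$

**Step 2: commutators are small on most dyadic blocks after time $L$.** Let

$$K_{m,n}(t)=\big\langle[W(A^tm),W(-n)]\psi,\psi\big\rangle .$$

The two relations in (1) give two expressions for it:

$$K_{m,n}(t)=\Big(e\big(\omega(n,A^tm)/N\big)-1\Big)F_{m,n}(t),\tag{9}$$

$$K_{m,n}(t)=\langle U^{-t}W(-n)\psi,W(-m)\psi\rangle-\langle U^tW(m)\psi,W(n)\psi\rangle.\tag{10}$$

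By (9), $|K_{m,n}(t)|\le C\lambda^{|t|}/N$ for $m,n\in\mathcal F$. Hence

$$\sum_{|t|\le L}|K_{m,n}(t)|\le C.\tag{11}$$

By (10) and the spectral theorem, the numbers $K_{m,n}(L+s)$, $s\in\mathbb Z$, are the Fourier coefficients of a complex measure on the circle of total variation at most $2$.

Convolve this measure with the de la Vallée Poussin kernel whose coefficients equal $1$ for $|s|\le L$ and vanish for $|s|\ge2L$. This kernel has $L^1$ norm at most $3$, and its coefficients lie in $[0,1]$. The result is a trigonometric polynomial of $L^1$ norm at most $6$. By (11), deleting its negative frequencies changes the $L^1$ norm by at most $C$.

Now apply (7). With $\kappa(t)=\max_{m,n\in\mathcal F}|K_{m,n}(t)|$, we get

$$\sum_{\substack{k\ge0\\2^{k+1}\le L}}\ \max_{2^k\le s<2^{k+1}}\kappa(L+s)^2\le C.\tag{12}$$

**Step 3: small commutators force near-integrality.** By van der Waerden's theorem, there is an $H$ such that every colouring of $\{0,\dots,H\}$ by $\mathcal F\times\mathcal F$ contains a monochromatic arithmetic progression of length $2d$.

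For $m,n\in\mathcal F$, $0\le u\le H$ and $1\le b\le H$, consider the linear map

$$\Psi:\mathbb K\to\mathbb Q^{2d},\qquad \Psi(X)=\big(\omega(n,A^{u+bi}Xm)\big)_{0\le i<2d}.$$

If $X\ne0$, then $A^uXm\neq0$. The vectors $A^{u+bi}Xm$ then span $\mathbb Q^{2d}$, because $A^b$ has irreducible characteristic polynomial. Since $n\ne0$, it follows that $\Psi(X)\neq0$. So $\Psi$ is an isomorphism. There are finitely many such maps, and we fix $q\ge1$ with $q\Psi^{-1}(\mathbb Z^{2d})\subset\mathcal O$ for all of them.

Given $t$, use (8) to colour each $u\in\{0,\dots,H\}$ by a pair $(m,n)$ with $|F_{m,n}(t+u)|\ge\varepsilon$. By (9), the number $\omega(n,A^{t+u}m)/N$ is then within $\kappa(t+u)/(4\varepsilon)$ of an integer. A monochromatic progression therefore provides one of the maps $\Psi$ for which $\Psi(A^t/N)$ is within $C\max_{0\le u\le H}\kappa(t+u)$ of $\mathbb Z^{2d}$. Applying $q\Psi^{-1}$ gives

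$$\delta(qA^t/N)\le C\max_{0\le u\le H}\kappa(t+u).\tag{13}$$

If $2^k\ge H$, then (13) bounds the $k$-th term of $\Sigma_q(N)$ by a constant times the sum of the terms $k$ and $k+1$ of (12). The finitely many remaining terms are bounded. Hence $\Sigma_q(N_j)$ is bounded. ∎

### 3.2 Proof of Proposition 6

Put $\delta_0=1/(1+\lambda)$. We begin with an observation familiar from the theory of Pisot numbers. Suppose that $\delta(A^uX)<\delta_0$ for $0\le u\le u_1$. Write $X=Y+E$, with $Y\in\mathcal O$ and $\|E\|=\delta(X)$. Then

$$\|A^uE\|=\delta(A^uX)\qquad(0\le u\le u_1).\tag{14}$$

Indeed, let $Y_u\in\mathcal O$ be nearest to $A^uX$, with $Y_0=Y$. Then $\|Y_{u+1}-AY_u\|<1$, so $Y_{u+1}=AY_u$.

Now suppose that $\Sigma_q(N)$ is bounded along a sequence $N\to\infty$.

**Case 1: some embedding $\tau$ satisfies $1\le|\tau A|<\lambda$.** Pass to a subsequence along which $qA^L/N$ converges to some $\Theta\in\mathbb R[A]$. Since $\lambda^{-1}<\lambda^L/N\le1$, we have $\tau\Theta=0$, while $\sigma\Theta\ne0$ whenever $|\sigma A|=\lambda$.

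Passing to the limit in each finite part of the sum gives

$$\sum_{k\ge0}\max_{2^k\le s<2^{k+1}}\delta(A^s\Theta)^2<\infty.$$

So $\delta(A^s\Theta)\to0$. By (14), for some large $s$ we have $A^s\Theta=Y+E$, with $Y\in\mathcal O$ and $A^uE\to0$ as $u\to\infty$. Thus $\sigma E=0$ whenever $|\sigma A|\ge1$.

Evaluating at $\tau$ gives $\tau Y=0$, so $Y=0$. Evaluating at an embedding with $|\sigma A|=\lambda$ gives $\sigma Y\ne0$. This is a contradiction.

**Case 2: every eigenvalue has modulus $\lambda$ or $\lambda^{-1}$.** Since $d\ge2$, there are distinct embeddings $\sigma,\tau$ with $|\sigma A|=|\tau A|=\lambda$. The number $\gamma=\sigma A/\tau A$ is not a root of unity, so its logarithmic Weil height $\mathrm{ht}(\gamma)$ is positive.

We use the following multiplicative form of a theorem of Baker [Ba], applied to the logarithms of $\gamma$, $-1$ and $\beta$.

> Let $\mathbb F\subset\mathbb C$ be a number field, $\gamma\in\mathbb F^\times$ and $\eta>0$. There is a constant $C$ such that, for $\beta\in\mathbb F^\times$ and integers $B\ge1$, the inequality $0<|\gamma^B\beta^{-1}-1|<e^{-\eta B}$ implies $B\le C(1+\mathrm{ht}(\beta))$.

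Call $k$ *bad* if the $k$-th term of $\Sigma_q(N)$ is at least $\delta_0^2$. The number of bad $k$ is bounded. Pass to a subsequence along which this number is constant and each of the ratios $2^k/L$, for $k$ bad and listed in order, converges. Choose $c\in(0,\frac14)$ smaller than all the nonzero limits. Then there are integers $s=s(N)\ge1$ with $s=o(L)$ such that

$$\delta(qA^{L+u}/N)<\delta_0\qquad(s\le u\le cL).$$

Write $qA^{L+s}/N=Y+E$ as in (14). For large $N$, (14) gives $|\sigma E|,|\tau E|\le\lambda^{-cL/2}$. The images of $qA^{L+s}/N$ under $\sigma$ and $\tau$ have modulus at least $1$, and their ratio is $\gamma^{L+s}$. So $Y\ne0$, and $\beta=\sigma Y/\tau Y$ satisfies

$$|\gamma^{L+s}\beta^{-1}-1|\le C\lambda^{-cL/2}.\tag{15}$$

Both $\beta$ and $\gamma$ lie in the splitting field of the characteristic polynomial. Also, $Y$ is an algebraic integer with $\|Y\|\le q\lambda^s+1$, so $\mathrm{ht}(\beta)=O(s)=o(L)$.

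The left side of (15) is nonzero for large $N$, since otherwise $\mathrm{ht}(\beta)=(L+s)\,\mathrm{ht}(\gamma)$. Baker's theorem now gives $L+s\le C(1+\mathrm{ht}(\beta))=o(L)$, a contradiction.

This proves Proposition 6, and with it Theorem B. ∎

## 4. Proof of Theorem C

Let $\alpha^{\pm1}$ be the eigenvalues of $A$, with $\lambda=|\alpha|>1$. Choose linear coordinates $v_\pm$ on $\mathbb R^2$ with $(Av)_\pm=\alpha^{\pm1}v_\pm$. The product $v_+v_-$ is a multiple of the integral quadratic form $\omega(v,Av)$, which has no nontrivial rational zero. So there is a $c_0>0$ with

$$|v_+v_-|\ge c_0\qquad(0\ne v\in\Lambda).\tag{16}$$

The integers $p_t=(\alpha^t-\alpha^{-t})/(\alpha-\alpha^{-1})$ satisfy $|p_t|\asymp\lambda^{|t|}$ for $t\neq0$, and

$$p_{-t}=-p_t,\qquad p_t\mid p_{tl},\qquad A^t=p_tA-p_{t-1}I,\qquad A^t-A^{-t}=p_t(A-A^{-1}).\tag{17}$$

This sequence is periodic modulo $4$, and $p_0=0$. So there are arbitrarily large $k_0$ with $4\mid p_{k_0}$. Fix one that is large in terms of $A$ and $n$. Put $M=2k_0$ and $B=A^M$.

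For a finitely supported integer sequence $\xi$, write

$$v(\xi)=\sum_l\xi_lB^ln,\qquad|\xi|^2=\sum_l\xi_l^2.$$

### 4.1 The Riesz product is mixing

We may assume $\lambda^M>3$. Looking at the $+$ coordinate then shows that the vectors $v(\xi)$ with all $\xi_l\in\{0,\pm1\}$ are distinct. So the partial products defining $\nu$ are probability densities whose Fourier coefficients stabilize. They converge weakly to a $B$-invariant probability measure $\nu$ with

$$\nu(e_v)=\begin{cases}4^{-|\xi|^2}&\text{if } v=v(\xi)\text{ with all }\xi_l\in\{0,\pm1\},\\0&\text{otherwise.}\end{cases}\tag{18}$$

Fix $v,w\in\Lambda$ and let $t$ be large. Suppose that $v+B^tw=v(\xi)$ as in (18). Put $u=\lfloor t/2\rfloor$, and split $\xi=\xi'+\xi''$ into its parts on $l\le u$ and on $l>u$. The lattice vector

$$z=v(\xi')-v=B^tw-v(\xi'')$$

satisfies $|z_+|\le3|n_+|\lambda^{Mu}$ and $|z_-|\le3|n_-|\lambda^{-M(u+1)}$. Since $M$ is large, (16) forces $z=0$. So $v$ and $w$ both have representations as in (18). Conversely, if they do, then for large $t$ the representations of $v$ and $B^tw$ have disjoint supports.

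In all cases, $\nu(e_{v+B^tw})=\nu(e_v)\nu(e_w)$ for large $t$. Hence $\nu$ is mixing for $B$.

Since $\nu(e_n)=\frac14$, the measures $\nu$ and $\mathrm{Leb}$ are distinct $B$-ergodic measures, so they are mutually singular. It follows that $\mu=\frac1M\sum_{i<M}A^i_*\nu$ is singular and $A$-ergodic.

### 4.2 Its quantization is positive

We use levels at which $A$ has a short period, as in [FND]. For $R\ge1$ put

$$P=2R+1,\qquad k=k_0P,\qquad N=|p_k|/2 .$$

Then $N$ is even, and (17) gives $B^P=A^{2k}\equiv I\pmod{2N}$. Also $N\asymp\lambda^{MR+M/2}$, with constants depending only on $A$.

On $\ell^2(\mathbb Z/N\mathbb Z)$ let

$$W(v)f(x)=e\Big(\frac{v_1v_2}{2N}+\frac{v_2x}N\Big)f(x+v_1).$$

Since $N$ is even, $W(Nv)=I$ for all $v$. The Stone–von Neumann theorem therefore provides $U$ satisfying (1). The operator $W(v)$ depends only on $v$ modulo $2N$, and $\mathrm{Tr}\,W(v)=0$ unless $v\in N\Lambda$.

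From now on, sequences $\xi$ are indexed by $-R\le l\le R$. Define

$$\rho=\frac1N\sum_{\xi\in\{0,\pm1\}^P}4^{-|\xi|^2}\,W(v(\xi)).$$

Conjugation by $U^M$ permutes the indices cyclically, so $\rho$ commutes with $U^M$.

**Lemma 7.** *If $M$ is large enough, then $\rho\ge0$ for every $R$.*

*Proof.* The argument is a discrete version of the positivity of anti-Wick quantization. Let $[l]\in\{-R,\dots,R\}$ denote the residue of $l$ modulo $P$. Define a real antisymmetric matrix $Q$ by

$$Q_{il}=\frac{\omega(n,An)\,p_{M[l-i]}}{2N}.$$

By (17) and the congruence $B^P\equiv I \pmod{2N}$,

$$\frac{\omega(v(\xi),v(\eta))}{2N}\equiv\xi\cdot Q\eta\pmod 1\qquad(\xi,\eta\in\mathbb Z^P).$$

The absolute row and column sums of $Q$ are at most $C\lambda^{MR}/N\le C'\lambda^{-M/2}$, where $C'$ depends only on $A$ and $n$. So for large $M$ the Hermitian matrix $\mathsf H=(2\log2)I-2\pi iQ$ is positive semidefinite.

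Fix a vector $f$ and put $g(\xi)=\langle W(v(\xi))f,f\rangle$. Consider the following two kernels on $\mathbb Z^P\times\mathbb Z^P$:

$$e(\xi\cdot Q\eta)\,g(\xi-\eta)=\langle W(v(\xi))f,W(v(\eta))f\rangle,$$

$$e(-\xi\cdot Q\eta)\,2^{-|\xi-\eta|^2}=2^{-|\xi|^2}2^{-|\eta|^2}\exp(\xi\cdot \mathsf H\eta).$$

The first is a Gram kernel. The second is positive semidefinite, by the Schur product theorem applied to the exponential series. Their product is therefore positive semidefinite, which says that $2^{-|\xi|^2}g(\xi)$ is a positive definite function on $\mathbb Z^P$.

By Bochner's theorem, this function equals $\int e(\xi\cdot\theta)\,dm(\theta)$ for a positive measure $m$ on $(\mathbb R/\mathbb Z)^P$. Hence

$$N\langle\rho f,f\rangle=\int\prod_l(1+\cos2\pi\theta_l)\,dm(\theta)\ge0.\qquad∎$$

Fix $w\in\Lambda$. For large $R$ and all $\xi\in\{0,\pm1\}^P$ we have $|(v(\xi)+w)_\pm|\le3|n_\pm|\lambda^{MR}$. The product of these two bounds is at most $C\lambda^{-M}N^2$, which is less than $c_0N^2$ because $M$ is large. By (16), the vector $v(\xi)+w$ lies in $N\Lambda$ only if it is zero. Comparing with (18), we obtain

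$$\mathrm{Tr}\big(\rho\,W(w)\big)=\nu(e_w)\qquad\text{for all large }R.$$

In particular $\mathrm{Tr}\,\rho=1$. So $\bar\rho=\frac1M\sum_{i=0}^{M-1}U^i\rho\,U^{-i}$ is a density matrix commuting with $U$, and $\mathrm{Tr}(\bar\rho\,W(w))\to\mu(e_w)$ for every $w$.

### 4.3 Passing to eigenvectors

The last step is the variance argument from the proof of quantum ergodicity. Diagonalize $\bar\rho=\sum_a\pi_a|\psi_a\rangle\langle\psi_a|$ in an orthonormal eigenbasis of $U$. For $w\in\Lambda$ and $T\ge1$ put

$$Z_T=\frac1T\sum_{t=0}^{T-1}W(A^tw)-\mu(e_w)I.$$

Then $\langle Z_T\psi_a,\psi_a\rangle=\langle W(w)\psi_a,\psi_a\rangle-\mu(e_w)$. By Cauchy–Schwarz and (1),

$$\begin{aligned}\limsup_{R\to\infty}\sum_a\pi_a\big|\langle W(w)\psi_a,\psi_a\rangle-\mu(e_w)\big|^2&\le\lim_{R\to\infty}\mathrm{Tr}(\bar\rho\,Z_T^*Z_T)\\&=\int\Big|\frac1T\sum_{t=0}^{T-1}e_{A^tw}-\mu(e_w)\Big|^2d\mu.\end{aligned}$$

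Since $\mu$ is ergodic, the last integral tends to $0$ as $T\to\infty$. So the left side is $0$.

Fix positive summable weights $(\varepsilon_w)_{w\in\Lambda}$. For each $R$, choose the eigenvector $\psi_a$ that minimizes

$$\sum_w\varepsilon_w\big|\langle W(w)\psi_a,\psi_a\rangle-\mu(e_w)\big|^2.$$

The minimum is at most the $\pi$-average of this quantity, which tends to $0$ by dominated convergence. These eigenvectors have semiclassical measure $\mu$. ∎
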